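\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{exa}[theo]{Example}
\numberwithin{equation}{section}
\newcommand{\Pp}{\mathbf P}
\newcommand{\Ee}{\mathbf E}
\newcommand{\FF}{\mathbf F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fii}{\mathfrak i}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}

\title{Arbitrary random walks on groups\\ and associated nilpotent geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound, from above and below, the maximum of the $n$-th convolution power of
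an arbitrary probability measure on an arbitrary countable group. The bounds
have universal constants. They involve volumes in nilpotent geometries of
bounded rank, selected by truncated first and second moments of the measure.
They match whenever the maximum is of doubling order, and no such geometry can
be sharp otherwise. For every walk of doubling order we obtain near-diagonal
estimates and H\"older continuity of caloric functions with the best general
exponent. This extends results of Chen, Kumagai, Saloff-Coste, Wang and Zheng on
symmetric long range walks on groups of polynomial growth. For their class of
walks, we also decide when the return probability estimate survives the removal
of symmetry.
\end{abstract}

\section{Introduction}

\subsection{Return probabilities and volume}

Let $\mu$ be a probability measure on a countable group $G$ with identity $e$.
The product $X_n$ of $n$ independent elements of law $\mu$ has law $\mu^{(n)}$,
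the $n$-th convolution power. We study the non-increasing function
$$M(n)=\max_{y\in G}\mu^{(n)}(y).$$
Put $\check\mu(y)=\mu(y^{-1})$. If $\mu=\check\mu$, then $M(2n)$ is the return
probability $\mu^{(2n)}(e)$. We write $f\lesssim g$ if $f\le Cg$ for a constant
$C$, and $f\asymp g$ if $f\lesssim g\lesssim f$. A positive non-decreasing
function $\FF$ is \emph{doubling} if $\FF(2n)\lesssim\FF(n)$.

For a symmetric, finitely supported, generating measure on a group of polynomial
growth, Varopoulos showed that $1/M(n)$ is comparable to the volume of the word
ball of radius $\sqrt n$; see \cite{VSC}. Long jumps call for other geometries.
Chen, Kumagai, Saloff-Coste, Wang and Zheng \cite{CKSWZ} consider convex
combinations
\begin{equation}\label{class}
\mu=\sum_{i=0}^kp_i\mu_i,\qquad
\mu_i(h)\asymp\frac{\mathbf 1_{H_i}(h)}{\phi_i(1+|h|_i)(1+|h|_i)^{d_i}}
\quad(i\ge1).
\end{equation}
Here $\mu_0$ has finite support, $H_i$ is a subgroup with word length $|\cdot|_i$
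and growth degree $d_i$, and $\phi_i$ is positive, increasing and regularly
varying of positive index. Put $\Phi_i(t)=t^2/\int_0^t2s\,ds/\phi_i(s)$.

\begin{theo}[{\cite[Theorem 4.3]{CKSWZ}}]\label{th-old}
Let $G$ have polynomial growth and let $\mu$ be as in \eqref{class}, with
$\mu(e)>0$ and generating support. Assume that the $\mu_i$ are symmetric and that
the $\Phi_i$ are totally ordered up to constants. Then
$\mu^{(n)}(e)\asymp1/\FF(n)$, where $\FF$ is the volume function of an explicit
quasi-norm adapted to $\mu$.
\end{theo}

Theorems 5.5 and 6.8 of \cite{CKSWZ} add near-diagonal estimates and H\"older
continuity of caloric functions, with an unspecified exponent. Our aim is to find
the adapted geometry without any assumption on the group or on the measure.

\subsection{Arbitrary driving measures}

A walk with drift spreads around a moving point, so we work in space-time. Let
$\nu=\mu\otimes\delta_1$ on $G\times\Z$, let $\Gamma$ be the subgroup generated by
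its support, and let $\tau:\Gamma\to\Z$ be the time coordinate. The $\nu$-walk is
$Z_n=\xi_1\cdots\xi_n=(X_n,n)$.

\begin{defin}
Let $\fg$ be a real nilpotent Lie algebra of dimension at most $r$, with a norm
such that $|[x,y]|\le|x||y|$. It is a group for the Baker--Campbell--Hausdorff
(BCH) product $x\cdot y$. Let $F$ be a group of order at most $r$ acting on $\fg$
by isometric automorphisms. We call $\fg\rtimes F$ a \emph{model of rank $r$} and
put $|(x,\sigma)|=|x|$.

A \emph{chart} of rank $r$ is any map $\theta=(x,\sigma)$ from a set
$S\subset\Gamma$ to the unit ball of such a model. Its \emph{cost} and its
\emph{balls} are
\begin{gather*}
\kappa(\theta)=\nu(\Gamma\setminus S)+\sum_{g\in S}\nu(g)|x(g)|^2
+\Big|\sum_{g\in S}\nu(g)x(g)\Big|,\\
B_\theta(R)=\big\{g_1^{\eps_1}\cdots g_j^{\eps_j}:\ j\ge0,\ g_i\in S,\
\eps_i=\pm1,\ |\theta(g_1)^{\eps_1}\cdots\theta(g_j)^{\eps_j}|\le R\big\}.
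\end{gather*}
Set $V_r(1)=1/M(1)$ and, for $n\ge2$,
$$V_r(n)=\frac1n\inf\{\#B_\theta(1):\ \theta\text{ of rank }r,\
\kappa(\theta)\le1/n\}\in(0,\infty].$$
\end{defin}

Only one step of the walk enters this definition. It is essential that a chart
need not come from a homomorphism of $\Gamma$. For instance, let $\mu$ be uniform
on $\{0,\pm1,\pm l\}\subset\Z$ with $l$ large. The chart
$(i+jl,1)\mapsto(i/\sqrt n,\,j/\sqrt n,\,1/n)$ on the support of $\nu$ has cost
$O(1/n)$, and its unit ball has $O(n^2)$ points, whatever $l$ is. It records that
the walk is two-dimensional until time $l^2$.

\begin{theo}\label{th-main}
For every $D\ge1$ there are $r$ and $C$ such that, for every probability measure
on every countable group and all $n\ge1$,
$$\frac1{C\,V_r(n)}\ \le\ M(n)\ \le\
C\max_{1\le m\le n}\Big(\frac mn\Big)^D\frac1{V_r(m)}.$$
The lower bound holds for every $r$, with $C$ depending only on $r$.
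\end{theo}

\begin{cor}\label{cor-main}
Let $\mu$ be arbitrary and let $\FF$ be doubling.
\begin{enumerate}
\item[$(1)$] $M\lesssim1/\FF$ if and only if $V_r\gtrsim\FF$ for every $r$.
\item[$(2)$] $M\asymp1/\FF$ if and only if $V_r\asymp\FF$ for every large $r$.
\item[$(3)$] $M\asymp1/V_r$ for some $r$ if and only if $1/M$ is doubling.
\end{enumerate}
\end{cor}

Thus doubling is exactly the condition under which a geometry of bounded rank
gives the order of $M$. We do not determine that order when doubling fails, for
instance when $M$ decays faster than every power. The constant $C$ in the upper
bound is ineffective, because it comes from \cite{BGT}.

The finer estimates are stated in terms of a single norm. A \emph{length} is a
subadditive function $L:\Gamma\to[0,\infty)$ with $L(e)=0$ and $L(g^{-1})=L(g)$.
Call it \emph{admissible} if $\Ee L(Z_j)^2\le j$ for all $j\ge1$, and put
$$\|g\|=\sup\{L(g):L\text{ admissible}\},\qquad B(t)=\{g\in\Gamma:\|g\|^2\le t\}.$$
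This is finite on the support of $\nu$, hence on $\Gamma$. The admissible lengths
$\mathbf 1_{g\ne e}$ and $\sqrt{|\tau|}$ show that
$\|g\|^2\ge\max\{1,|\tau(g)|\}$ for $g\ne e$. Write $p(y,n)=\mu^{(n)}(y)$.

\begin{theo}\label{th-reg}
If $1/M$ is doubling, there is $C$ such that the following hold for all $n\ge1$
and $t,R>0$.
\begin{enumerate}
\item[$(1)$] $\#B(n)\asymp n/M(n)$ and $\Pp(\max_{j\le n}\|Z_j\|^2>t)\le Cn/t$.
\item[$(2)$] If $\tau(z)=n$ and $\tau(g)\ge-n/2$, then
$|p(zg)-p(z)|\le C\|g\|n^{-1/2}M(n)$. In particular, $p\asymp M(n)$ on $zB(n/C)$
when $p(z)=M(n)$.
\item[$(3)$] If $\tau(g)\ge0$, then
$\sum_{\tau(z)=n}|p(zg)-p(z)|\le C\|g\|n^{-1/2}$.
\item[$(4)$] If $u$ is bounded on $\Gamma$ and $u=u*\nu$ on $B(R)$, then
$$|u(z)-u(z')|\le C\|z^{-1}z'\|\,R^{-1/2}\|u\|_\infty,\qquad z,z'\in B(R/4).$$
\end{enumerate}
\end{theo}

The equation $u=u*\nu$ is the parabolic equation $u_{n+1}=u_n*\mu$ of
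\cite{CKSWZ}. The exponent in (4) cannot be raised in general
(Example \ref{exa-opt}).

For the measures \eqref{class}, Theorem \ref{th-class} below computes $V_r$ and
$\|\cdot\|$. It extends Theorem \ref{th-old}, with neither symmetry nor ordering.
For power laws it reads as follows.

\begin{theo}\label{th-power}
Let $G$ be infinite of polynomial growth and let $\mu$ be as in \eqref{class},
with $\phi_i(t)=(1+t)^{\alpha_i}$ and $\alpha_i\in(0,2)\setminus\{1\}$. Assume that
$\mu(e)>0$ and that the support generates $G$ as a semigroup. Then
$M(n)\asymp n^{-d}$, with $d$ given by \eqref{d}. If every $\mu$-integrable
homomorphism $G\to\R$ has mean zero, then $\mu^{(n)}(e)\asymp n^{-d}$, and $d$ is
the exponent of $(\mu+\check\mu)/2$. Otherwise $\mu^{(n)}(e)=o(n^{-d})$.
\end{theo}

\subsection{Earlier work}

The geometries of \cite{CKSWZ} build on Saloff-Coste and Zheng \cite{SCZ}. Later
papers prove limit theorems \cite{CKSWZ2} and treat further families of symmetric
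stable-like measures \cite{SZ1,SZ2}. On $\Z^d$, truncated moments give the order
of $M$ for stochastically compact laws \cite{GJP,Gri}. Our cost is a version of
Pruitt's function \cite{Pru}. The effect of a drift on the weights of commutators,
under moment assumptions, is described by B\'enard and Breuillard \cite{BB}.

The closest predecessor of Theorem \ref{th-main} is Tao's pair of inverse and
direct theorems for symmetric measures \cite[Theorems 1.12 and 1.13]{Tao}. His
inverse theorem assumes polynomial decay at one time $n$ and discards mass
$n^{-1+\eps}$, while his direct theorem discards none. He suggests that a
non-symmetric form should exist; see also \cite{Ngu}. Proposition \ref{pro-inv}
is such a form. It uses information at all times up to $2n$, and it is matched
exactly by Proposition \ref{pro-dir}.

Like Tao, we rely on the Breuillard--Green--Tao theorem and on a finite set of
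cosets. The comparison of progressions with boxes in a Lie algebra, and the
removal of short relations, follow ideas of \cite{BG,TT}. Section \ref{sec-near}
adapts an argument of Hebisch and Saloff-Coste \cite{HS}. The use of entropy for
gradient estimates comes from \cite{KV,EK,BDKY}, and the logarithmic estimate in
Section \ref{sec-return} is in the manner of Moser.

\subsection{Guide to the reader}

Section \ref{sec-geom} contains two lemmas on models. Sections \ref{sec-up} and
\ref{sec-low} prove Theorem \ref{th-main} and its corollary. In these three
sections, constants depend only on the parameters named in each statement.
Sections \ref{sec-near} and \ref{sec-holder} prove Theorem \ref{th-reg}, and
Section \ref{sec-class} treats the measures \eqref{class}. There, constants may
depend on $\mu$.

\section{Geometries for arbitrary random walks}\label{sec-geom}

\subsection{Models and charts}

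Fix a model of rank $r$. The BCH formula gives
\begin{equation}\label{bch1}
|u_1\cdots u_j|\le C(r)(\lambda+\lambda^r),\qquad\lambda=|u_1|+\dots+|u_j|,
\end{equation}
for all elements $u_i$ of the model. For $x,y\in\fg$ of norm at most $R$, it gives
\begin{equation}\label{bch2}
\begin{gathered}
|x\cdot y-x-y|\le C|x||y|,\qquad |(-x)\cdot y|\le C|x-y|,\\
|x\cdot y-x-J_xy|\le C|y|^2,
\end{gathered}
\end{equation}
where $C=C(r,R)$ and $J_x$ is linear of norm at most $C$. John's ellipsoid gives
an $F$-invariant Euclidean norm with $|x|\le|x|_2\le\sqrt r\,|x|$. We write
$\gamma_l$ for the terms of a lower central series.

By \eqref{bch2}, the ball of radius $R$ of the model splits into $C(r,R)$ pieces
within each of which $|u^{-1}v|\le1$. So if $\Delta$ is a subgroup of the product
of any group with the model, then
\begin{equation}\label{cover}
\#\{g:(g,u)\in\Delta,\ |u|\le R\}\le C(r,R)\,\#\{g:(g,u)\in\Delta,\ |u|\le1\}.
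\end{equation}
In particular, $\#B_\theta(R)\le C\#B_\theta(1)$. We also use the notation
$\kappa(\theta)$ and $B_\theta(R)$ for maps that leave the unit ball. Removing
from $S$ the points where $|\theta|>1$ turns such a map into a chart. This at most
triples the cost and does not enlarge the balls.

\subsection{Lifting nilprogressions}

Let $u_1,\dots,u_d$ generate a nilpotent group of step at most $s$, and let
$l_1,\dots,l_d$ be positive integers. The \emph{nilprogression} $P(u;l)$, of rank
$d$ and step $s$, is the set of values of the words in which each $u_i^{\pm1}$
occurs at most $l_i$ times. A map $\psi$ on a subset of a group is
\emph{multiplicative} if $\psi(gg')=\psi(g)\psi(g')$ whenever $g,g',gg'$ belong to
its domain.

\begin{lem}\label{lem-lift}
For $P=P(u;l)$ there is a multiplicative map $\psi$ from $P$ to a model $\fg$ of
rank $C$, with $F$ trivial, such that $|\psi|\le C$ and $\#B_\psi(1)\le C\#P^C$.
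Here $C=C(d,s)$.
\end{lem}

\begin{proof}
Let $\mathfrak f$ be the free $s$-step nilpotent Lie algebra on $e_1,\dots,e_d$.
The $e_i$ generate a free nilpotent group $\tilde N\subset\mathfrak f$. Define the
homomorphism $\pi$ on $\tilde N$ by $\pi(e_i)=u_i$, and put $\tilde P=P(e;l)$. Norm
$\mathfrak f$ by the symmetric convex hull of all iterated brackets of the vectors
$l_ie_i$. This is a model, and $\tilde P$ has bounded norm by \eqref{bch1}.

Conversely, each $w\in\tilde N$ of bounded norm lies in $\tilde P^C$. Indeed,
suppose that $w\in\gamma_j(\tilde N)$. Modulo $\gamma_{j+1}$, it is an integer
combination of basic brackets of length $j$. The coefficient of a bracket with
letters $e_{i_1},\dots,e_{i_j}$ is $O(l_{i_1}\cdots l_{i_j})$, because
$e_i\mapsto l_ie_i$ maps a fixed ball onto our unit ball. Expanding in mixed radix,
this coefficient is a sum of boundedly many products $m_1\cdots m_j$ with
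$|m_a|\le l_{i_a}$. Each product is realized, modulo $\gamma_{j+1}$, by a group
commutator of the elements $e_{i_a}^{m_a}$. So some $w'\in\tilde P^C$ is congruent
to $w$, and we repeat the argument with $w'^{-1}w\in\gamma_{j+1}(\tilde N)$.

Let $R$ bound the norm on $\tilde P^3$. For an ideal $\fii$, let $|\cdot|_\fii$ be
the quotient norm on $\mathfrak f/\fii$, and put
$b(\fii)=\#\pi\{w\in\tilde N:|w|_\fii\le1\}$. We have shown that $b(0)\le\#P^C$.

Suppose that some $v\in\ker\pi\setminus\fii$ has $|v|_\fii\le R$. As long as a
group commutator of $v$ with some $e_i$ is not in $\fii$, replace $v$ by it. After
at most $s$ replacements, $v\in\ker\pi\setminus\fii$ is central modulo $\fii$ and
$|v|_\fii\le C$. Put $\fii'=\fii+\R v$. If $|w|_{\fii'}\le1$, then
$|w-\lambda v|_\fii\le1$ for some real $\lambda$. The element
$wv^{-\lfloor\lambda\rfloor}$ has the same image as $w$ under $\pi$, and its norm
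modulo $\fii$ is at most $1+C$. Hence $b(\fii')\le Cb(\fii)$ by \eqref{cover}.

Starting from $\fii=0$, we reach in at most $\dim\mathfrak f$ steps an ideal with
$b(\fii)\le C\#P^C$ that contains $\ker\pi\cap\tilde P^3$. For $g\in P$, choose
$w\in\tilde P$ with $\pi(w)=g$ and put $\psi(g)=w+\fii$. This map is
multiplicative, and $\#B_\psi(1)\le b(\fii)$.
\end{proof}

\subsection{Recentering}

The next lemma turns confinement into bounds on one step. It needs no information
on how fast the walk mixes on $F$.

\begin{lem}\label{lem-center}
Let $\zeta_i$ be independent copies of a random element $\zeta$ of a model of rank
$r$, with $|\zeta|\le R$. Assume that
$\Pp(\max_{j\le k}|\zeta_1\cdots\zeta_j|\le R)\ge1/2$ for some $k\ge1$. Then there
is $\chi\in\fg$ with $|\chi|\le C$ such that $\chi^{-1}\zeta\chi=(x,\sigma)$
satisfies $\Ee|x|^2+|\Ee x|\le C/k$. Here $C=C(r,R)$.
\end{lem}

\begin{proof}
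Write $\zeta_1\cdots\zeta_j=(Y_j,\sigma_j)$. Cut the path each time the product
since the previous cut has norm greater than $R$. The pieces are independent and
have bounded norm, and each is longer than $k$ with probability at least $1/2$.
So the number of pieces up to time $k$ has a geometric tail. By \eqref{bch1},
every moment of $\max_{j\le k}|Y_j|$ is bounded. This property, and the
boundedness of $\zeta$, persist under conjugation by bounded elements.

Let $\fg_l$ be the orthogonal complement of $\gamma_{l+1}(\fg)$ in $\gamma_l(\fg)$.
It is $F$-invariant. Write $x_l$ for the component of $x$ in $\fg_l$, and $x_{<l}$
for the sum of the earlier components. Assume, by induction on $l$, that
$\zeta=(x,\sigma)$ already satisfies $\Ee|x_{<l}|^2+|\Ee x_{<l}|\le C/k$.

We have $(y\cdot x)_l=y_l+x_l+Q(y_{<l},x_{<l})$, where $Q$ is a polynomial with
bounded coefficients and $Q(y,0)=0$. Therefore
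$$(Y_j)_l=W_j+\sum_{i<j}Q\big((Y_i)_{<l},\sigma_ix_{<l}(\zeta_{i+1})\big),
\qquad W_j=\sum_{i<j}\sigma_ix_l(\zeta_{i+1}).$$
Given the first $i$ steps, the $i$-th value of $Q$ has mean and second moment at
most $C(1+|Y_i|)^C/k$. The sum of these values is thus bounded in $L^2$ for
$j\le k$, and so $\Ee|W_j|_2^2\le C$.

Let $A$ be the affine isometry $y\mapsto x_l+\sigma y$ of $\fg_l$, independent of
the $\zeta_i$. Then $AW_j$ has the law of $W_{j+1}$. Let $I$ be independent and
uniform on $\{0,\dots,k-1\}$, and put $\chi=\Ee W_I$. Then
$\Ee(A\chi-\chi)=\Ee W_k/k$. Also $AW_I-\chi=\sigma(W_I-\chi)+(A\chi-\chi)$, where
$W_I-\chi$ is centered and independent of $A$. Hence
$$\Ee|A\chi-\chi|_2^2=\Ee|W_{I+1}-\chi|_2^2-\Ee|W_I-\chi|_2^2
\le\frac1k\Ee|W_k-\chi|_2^2\le\frac Ck.$$
Conjugation by $\chi$ leaves $x_{<l}$ unchanged and replaces $x_l$ by
$A\chi-\chi$. This completes the induction.
\end{proof}

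\section{Upper bounds}\label{sec-up}

\subsection{Test functions in space-time}

Put $a(n)=\|\mu^{(n)}\|_2^2$. This is non-increasing, and $M(2n)\le a(n)\le M(n)$.
Define
$$f_n=\sum_{i=n}^{2n-1}\nu^{(i)},\qquad
\ell_n(g)=\|\delta_g*f_n-f_n\|_2,\qquad
\varphi_n(g)=\frac{\langle\delta_g*f_n,f_n\rangle}{\|f_n\|_2^2}.$$
The function $\ell_n$ is a length, and $\varphi_n=1-\ell_n^2/(2\|f_n\|_2^2)\ge0$.
The measures $\nu^{(i)}$ have disjoint supports. Hence $\|f_n\|_2^2\ge na(2n)$ and
\begin{equation}\label{key}
\Ee\,\ell_n(Z_j)^2=2\langle f_n-\nu^{(j)}*f_n,f_n\rangle
=2\sum_{i=n}^{n+\min\{j,n\}-1}a(i)\le2j\,a(n).
\end{equation}
Since $\sum_g\varphi_n(g)=n^2/\|f_n\|_2^2$, we also have
\begin{equation}\label{size}
\#\{g:\ell_n(g)\le\|f_n\|_2\}=\#\{\varphi_n\ge1/2\}\le2n/a(2n).
\end{equation}

\subsection{Construction of an adapted chart}

A \emph{coset nilprogression} $HP$ is the preimage of a nilprogression $P$ under a
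homomorphism with finite kernel $H$. We use the following combination of
\cite[Section 3]{Tao08} and \cite[Theorem 2.10]{BGT}.

\begin{theo}[Tao; Breuillard, Green and Tao]\label{th-bgt}
Let $E$ be a finite symmetric subset of a group, with $e\in E$ and
$\#E^3\le K\#E$. Then $\#E^j\le C(K,j)\#E$ for all $j$. Moreover, $E^{12}$ contains
a coset nilprogression $HP$ of rank and step at most $C(K)$, with
$\#E\le C(K)\#HP$.
\end{theo}

\begin{pro}\label{pro-inv}
Given $A,D\ge1$, there are $r$ and $C$ with the following property. If $n\ge C$ and
\begin{equation}\label{good}
a(j)\le A(n/j)^Da(2n)\qquad\text{for }1\le j\le n,
\end{equation}
then there is a chart $\theta$ of rank $r$ with $\kappa(\theta)\le C/n$ and
$\#B_\theta(1)\le Cn/a(2n)$.
\end{pro}

\begin{proof}
(1) \emph{A set of small tripling.} Put $L=\ell_n/\|f_n\|_2$ and $E=\{L\le1/3\}$.
By \eqref{key} and \eqref{good},
\begin{equation}\label{Lsq}
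\Ee L(Z_j)^2\le2Aj/n.
\end{equation}
For $j\le n/(36A)$ we get $\Pp(Z_j\in E)\ge1/2$. By the Cauchy--Schwarz inequality,
$E$ then has at least $1/(4a(j))$ points at time $j$. Summing over
$n/(72A)\le j\le n/(36A)$ and using \eqref{good} gives $\#E\ge cn/a(2n)$. On the
other hand, $\#E^3\le2n/a(2n)$ by \eqref{size}. So Theorem \ref{th-bgt} applies.

Let $HP$, with $P=P(u;l)$, be the resulting coset nilprogression, and let $N$ be
the group it generates. Choose a maximal set $X\subset E$ for which the sets $yHP$,
$y\in X$, are disjoint. Then $\#X\le C$ and $E\subset XHP^2$. Form a nilprogression
$P'$ in $N/H$ by doubling the $l_i$ and adding the images of $X\cap N$ as
generators of length $1$. Then $E\cap N\subset HP'$. Every word of $P'$ splits into
boundedly many words of $P$ and letters of $X^{\pm1}$, so $HP'\subset E^C$.
Lemma \ref{lem-lift}, composed with $N\to N/H$, gives a multiplicative map
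$\psi:E\cap N\to\fg$ with
$$|\psi|\le C,\qquad\#B_\psi(1)\le C\#(HP')^C\le Cn/a(2n).$$

(2) \emph{Passing to the cosets.} The set $E$ meets boundedly many left cosets of
$N$. By the pigeonhole principle, there is $\eta\in[c,1/9]$ such that
$S=\{L\le\eta\}$ and $\{L\le2\eta\}$ meet the same cosets $t_1N,\dots,t_qN$. Take
$t_i\in S$ and $t_1=e$. For $g\in S$ we can write
$$gt_i=t_{\sigma_g(i)}n_i(g),\qquad n_i(g)\in S^3\cap N\subset E\cap N,$$
where $\sigma_g$ belongs to the symmetric group $\mathfrak S_q$. Give $\fg^q$ the
maximum norm, let $\mathfrak S_q$ permute the coordinates, and put
$$\theta(g)=(x(g),\sigma_g)\in\fg^q\rtimes\mathfrak S_q,\qquad
x(g)_{\sigma_g(i)}=\psi(n_i(g)).$$
The identity $n_i(gg')=n_{\sigma_{g'}(i)}(g)\,n_i(g')$ shows that $\theta$ is
multiplicative on $S$. Similarly, a product $g_1\cdots g_j$ of elements of $S$
equals some $t_i$ times a word in $E\cap N$, and the $\psi$-product of that word is
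a coordinate of $\theta(g_1)\cdots\theta(g_j)$. Since $S$ is symmetric,
$\#B_\theta(1)\le q\,\#B_\psi(1)$.

(3) \emph{The cost.} By \eqref{Lsq}, $\nu(\Gamma\setminus S)\le C/n$, and there is
an integer $k\asymp n$ such that $\Pp(L(Z_j)>\eta/4)\le1/4$ for $j\le k$. Stopping
when $L(Z_j)$ first exceeds $\eta/2$, we get
$$\tfrac34\,\Pp\big(\max_{j\le k}L(Z_j)>\eta/2\big)\le\Pp(L(Z_k)>\eta/4)\le\tfrac14.$$
So, with probability at least $2/3$, all $Z_j$ and $\xi_j$ with $j\le k$ lie in $S$.
On that event $\theta(\xi_1)\cdots\theta(\xi_j)=\theta(Z_j)$, which has bounded
norm. Apply Lemma \ref{lem-center} to $\zeta=\theta(\xi_1)$, taken to be the
identity when $\xi_1\notin S$. The map $\chi^{-1}\theta\chi$ has cost at most
$C/n$, and its unit ball lies in $B_\theta(C)$. Finally, remove the points where
its norm exceeds $1$ and use \eqref{cover}.
\end{proof}

\section{Lower bounds}\label{sec-low}

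\begin{lem}\label{lem-exit}
Let $\theta$ be a chart of rank $r$, and let $T$ be the first $j$ such that
$\xi_j\notin S$ or $|\theta(\xi_1)\cdots\theta(\xi_j)|>1$. Then
$\Pp(T\le k)\le C(r)\,k\,\kappa(\theta)$.
\end{lem}

\begin{proof}
Extend $\theta$ by the identity outside $S$, and write
$\theta(\xi_1)\cdots\theta(\xi_j)=(Y_j,\sigma_j)$. Then
$Y_{j+1}=Y_j\cdot\sigma_jx(\xi_{j+1})$. If $|Y_j|\le1$, the last estimate in
\eqref{bch2} shows that the conditional mean of $|Y_{j+1}|_2^2-|Y_j|_2^2$ is at most
$$C|\Ee x(\xi_1)|+C\,\Ee|x(\xi_1)|^2\le C\kappa(\theta).$$
Optional stopping gives $\Pp(\max_{j\le k}|Y_j|>1)\le Ck\kappa(\theta)$. It remains
to add $k\,\nu(\Gamma\setminus S)$.
\end{proof}

\begin{pro}\label{pro-dir}
For all $r$ and $n\ge2$, we have $M(2n)\ge c(r)/V_r(n)$.
\end{pro}

\begin{proof}
Let $\kappa(\theta)\le1/n$ and put $k=\max\{1,\lfloor n/(2C(r))\rfloor\}$. Then
$\Pp(T>k)\ge1/2$. For $k=1$ this holds because $\nu(S)\ge1/2$, and otherwise it
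follows from Lemma \ref{lem-exit}. Boundedly many independent blocks of length $k$
cover $4n$ steps. By \eqref{bch1}, there is $R=R(r)$ such that, with probability at
least $c$, $Z_j\in B_\theta(R)$ for all $j\le4n$. Each point of $\Gamma$ is charged
by at most one $\nu^{(j)}$. Therefore
$$cn\le\sum_{j=2n}^{4n}\Pp(Z_j\in B_\theta(R))\le M(2n)\,\#B_\theta(R)
\le CM(2n)\,\#B_\theta(1).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
The case $n=1$ is trivial, and Proposition \ref{pro-dir} gives the lower bound for
$n\ge2$. For the upper bound, choose $k\le n/2$ maximizing $k^Da(k)$. Then
$$M(n)\le a(\lfloor n/2\rfloor)\le C(k/n)^Da(k).$$
If $k$ is below a constant depending on $D$, the right side is at most
$Cn^{-D}M(1)$, which is covered by the term $m=1$. Otherwise \eqref{good} holds
with $\lfloor k/2\rfloor$ in place of $n$ and $A=3^D$. Proposition \ref{pro-inv}
then gives $m\in[2,k]$ with $m\asymp k$ and $V_r(m)\le C/a(k)$.
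\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
Choose $D$ such that $\FF(n)\lesssim(n/m)^D\FF(m)$ for $m\le n$.
Theorem \ref{th-main} gives (1) and the ``if'' part of (2). If $M\asymp1/\FF$, then
\eqref{good} holds for all $n$ with a fixed $A$. Applying Proposition
\ref{pro-inv} at a large fixed multiple of $n$ gives $V_r(n)\lesssim\FF(n)$ for
large $r$. With (1), this proves (2). Taking $\FF=1/M$ gives one implication in
(3), and Proposition \ref{pro-dir} gives the other.
\end{proof}

\section{Pseudo-Poincar\'e inequality and near-diagonal estimates}\label{sec-near}

By \eqref{key}, $\ell_n/\sqrt{2a(n)}$ is admissible. The same computation applies
to right translates. So, for every $\mu$,
\begin{equation}\label{PP}
\|\delta_g*f_n-f_n\|_2^2\le2a(n)\|g\|^2,\qquad
\|f_n*\delta_g-f_n\|_2^2\le2a(n)\|g\|^2.
\end{equation}
With \eqref{size}, this gives
\begin{equation}\label{nash}
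\#B\Big(\frac{n\,a(2n)}{2a(n)}\Big)\le\frac{2n}{a(2n)}.
\end{equation}
In the rest of this section and in the next, $1/M$ is doubling, so that
$a\asymp M$. Put
$$\cP u(z)=\Ee u(z\xi_1),\qquad|\nabla u|^2(z)=\Ee|u(z\xi_1)-u(z)|^2.$$

\begin{lem}\label{lem-cut}
There are $c,C_0>0$ such that
$B(cn)\subset\{\varphi_n\ge1/2\}\subset\{\varphi_n\ge1/4\}\subset B(C_0n)$.
Moreover, $|\cP\varphi_n-\varphi_n|+|\nabla\varphi_n|^2\le C/n$.
\end{lem}

\begin{proof}
The first inclusion follows from \eqref{PP}. If $L$ is admissible, then
$L(g)\le L(z)+L(g^{-1}z)$, so
$$L(g)\sum_zf_n(g^{-1}z)f_n(z)\le2\|f_n\|_\infty\sum_zL(z)f_n(z)
\le2M(n)\,n\sqrt{2n}.$$
Thus $\varphi_n(g)\|g\|\le C\sqrt n$, which gives the last inclusion. Since
$\nu*f_n-f_n=\nu^{(2n)}-\nu^{(n)}$, we have
$|\cP\varphi_n-\varphi_n|\le\|f_n\|_\infty/\|f_n\|_2^2\le C/n$. Finally,
$|\varphi_n(zg)-\varphi_n(z)|\le\ell_n(g)/\|f_n\|_2$, and \eqref{key} bounds
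$|\nabla\varphi_n|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-reg}$(1)$ and $(2)$]
Optional stopping for $1-\varphi_m(Z_j)$ shows that the walk leaves $B(C_0m)$ by
time $n$ with probability at most $Cn/m$. This is the second claim in (1). It
implies
$$n/2\le\sum_{j=n}^{2n}\Pp(Z_j\in B(Cn))\le M(n)\,\#B(Cn).$$
With \eqref{nash} and doubling, this proves (1).

The bound in (2) is trivial if $n<8$ or $\tau(g)>n/2$. Otherwise, put
$m=\lfloor n/8\rfloor$ and $f'=\sum_{j=m}^{2n}\nu^{(j)}$. Then $f'*f_m=mp$ at all
times in $[3m,2n]$. By \eqref{PP},
$$m\,|p(zg)-p(z)|\le\|f'\|_2\,\|f_m(\cdot\,g)-f_m\|_2\le C\sqrt n\,M(n)\|g\|.\qedhere$$
\end{proof}

We record a consequence. For each $\eps>0$ there is $C_\eps$ such that
\begin{equation}\label{where}
\tau(z)=n,\quad p(z)\ge\eps M(n)\qquad\Longrightarrow\qquad z\in B(C_\eps n).
\end{equation}
Indeed, by (1) and (2), the walk spends expected time at least $c'_\eps n$ in
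$zB(c_\eps n)$ before time $2n$. In that period it spends expected time at most
$Cn^2/t$ outside $B(t)$. So the two balls meet for $t$ a large multiple of $n$.

\section{H\"older continuity of caloric functions}\label{sec-holder}

The hypothesis and the norm $\|\cdot\|$ are unchanged when $(\nu,\tau)$ is replaced
by $(\check\nu,-\tau)$. It is therefore enough to prove (3) for left translates,
which is \eqref{tv} below, and (4) for solutions of $u=\cP u$.

\begin{lem}
For all $n\ge0$ and all $g$ with $k=\tau(g)\ge0$,
\begin{gather}
\Ee\|\delta_{Z_j}*\nu^{(n)}-\nu^{(n+j)}\|_1^2\le Cj/(n+1),\label{pinsker}\\
\|\delta_g*\nu^{(n)}-\nu^{(n+k)}\|_1\le C\|g\|/\sqrt{n+1}.\label{tv}
\end{gather}
\end{lem}

\begin{proof}
Let $t\ge1$ be an integer. By Theorem \ref{th-reg}(1), $B(Ct)$ contains a point at
each of the times $0,\dots,t$. Translating a time slice of $B(t)$ by these points
gives disjoint subsets of $B(C't)$. So each slice has at most $C/M(t)$ elements.

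Let $\cH_n$ be the entropy of $Z_n$, and let $I$ be the least $i\ge0$ with
$Z_n\in B(2^in)$. Then $\Pp(I>i)\le C2^{-i}$. Conditioning on $I$ and using
doubling gives $\cH_n\le\log(1/M(n))+C$. Also $\cH_n\ge\log(1/M(n))$, so
$\cH_{2n}-\cH_n\le C$. The increments of $\cH_n$ are non-increasing \cite{KV},
whence $\cH_{n+1}-\cH_n\le C/(n+1)$. By Pinsker's inequality, the left side of
\eqref{pinsker} is at most $2(\cH_{n+j}-\cH_n)$. This proves \eqref{pinsker}.

Consider the length $L(g)=m^{-1}\|\delta_g*f_m-f_m\|_1$. We have
$\|\nu^{(j)}*f_m-f_m\|_1=2\min\{j,m\}$, so \eqref{pinsker} gives
$\Ee L(Z_j)^2\le Cj/m$. Hence $L(g)\le C\|g\|/\sqrt m$. The left side of \eqref{tv}
is non-increasing in $n$, and $mL(g)$ is at least the sum of its values at
$m,\dots,2m-1-k$. Taking $m=\lfloor n/2\rfloor$ proves \eqref{tv} when $n\ge2$ and
$k\le m/2$. The remaining cases are trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-reg}$(4)$]
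Let $|v|\le1$ and $w=v-\cP v$. For all $n\ge1$ and $z,g\in\Gamma$, we claim that
\begin{equation}\label{global}
|v(zg)-v(z)|\le C\Lambda\|g\|,\qquad|\nabla v|\le C\Lambda,\qquad
\Lambda=n^{-1/2}+n^{1/2}\|w\|_\infty.
\end{equation}
For the first bound we may assume that $0\le k=\tau(g)\le\|g\|^2\le n$. Compare
\begin{align*}
v(zg)&=\cP^nv(zg)+\sum_{j<n}\cP^jw(zg),\\
v(z)&=\cP^{n+k}v(z)+\sum_{j<n}\cP^{j+k}w(z)+\sum_{j<k}\cP^jw(z)
\end{align*}
term by term, using \eqref{tv} and $k\le\|g\|\sqrt n$. For the second bound, take
$g=\xi_1$ and use \eqref{pinsker} with Minkowski's inequality.

Let $\omega(T)\le2$ be the supremum of $|\nabla u|(e)$ over all $u$ with $|u|\le1$
and $u=\cP u$ on $B(T)$. Let $T$ be large, and let $|u|\le1$ satisfy $u=\cP u$ on
$B(4T)$. By left invariance, $|\nabla u|\le\omega(T)$ on $B(T)$.

Compose $\varphi_m$, $m=\lfloor T/C_0\rfloor$, with a fixed smooth function that
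rises from $0$ at $1/4$ to $1$ at $1/2$. By Lemma \ref{lem-cut}, we obtain a
function $0\le\zeta\le1$, supported in $B(T)$ and equal to $1$ on $B(cT)$, with
$|\cP\zeta-\zeta|+|\nabla\zeta|^2\le C/T$. Put $v=u\zeta$. Outside $B(T)$, we have
$|v-\cP v|\le\cP\zeta\le C/T$. On $B(T)$,
$$\cP v-v=u(\cP\zeta-\zeta)
+\Ee\big[(u(\cdot\,\xi_1)-u)(\zeta(\cdot\,\xi_1)-\zeta)\big].$$
Consequently,
\begin{equation}\label{rhs}
\|v-\cP v\|_\infty\le C/T+C\omega(T)/\sqrt T.
\end{equation}
Since $\zeta(e)=1$, we have $|\nabla u|(e)\le|\nabla v|(e)+|\nabla\zeta|(e)$. Use
\eqref{global} with $n=\lceil\eps T\rceil$, where $\eps$ is small and fixed. For
all large $T$ we get
$$\omega(4T)\le\tfrac14\,\omega(T)+C/\sqrt T.$$
It follows that $\omega(T)\le C/\sqrt T$, so the right side of \eqref{rhs} is at
most $C/T$. Now \eqref{global} with $n=\lceil T\rceil$ gives
$|u(g)-u(e)|\le C\|g\|/\sqrt T$ on $B(cT)$. This bound is trivial outside $B(cT)$,
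and also for bounded $T$. To finish, apply it to $u(z\,\cdot)$ with $T=R/16$.
\end{proof}

\begin{exa}\label{exa-opt}
Let $\mu$ be uniform on $\{-1,0,1\}\subset\Z$. The length $|y|$ is admissible, so
$|y|\le\sqrt R$ on $B(R)$. The function $y/(1+\sqrt R)$, truncated at $\pm1$, is
caloric on $B(R)$, and its values at $(0,0)$ and $(1,0)$ differ by about
$R^{-1/2}$. So no higher power of $\|z^{-1}z'\|R^{-1/2}$ can appear in
Theorem \ref{th-reg}(4).
\end{exa}

\section{Long range jumps on groups of polynomial growth}\label{sec-class}

Let $G$ be infinite of polynomial growth and let $\mu$ be as in \eqref{class}.
Assume that $\mu(e)>0$ and that the support generates $G$ as a semigroup. Then
$\Gamma=G\times\Z$. We absorb the terms with finite $H_i$ into $\mu_0$ and normalize
$\Phi_i(1)=1$. Put $\rho_i=\Phi_i^{-1}$ for $i\ge1$, and $\rho_0(t)=\sqrt t$. These
functions are doubling. Since $\Phi_i(s)/s^2$ is non-increasing,
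$\rho_i(u)\le\sqrt{u/t}\,\rho_i(t)$ for $1\le u\le t$.

\subsection{The adapted geometry}

By Gromov's theorem, $G$ has a torsion-free nilpotent normal subgroup $N$ of finite
index. We view $N$ as a lattice in its Malcev algebra $\fn$, and put $F=G/N$. There
is an embedding $g\mapsto(x(g),\bar g)$ of $G$ in $\fn\rtimes F$ which is the
identity on $N$, with $x(g)$ and the action of $F$ rational. (The extension splits
over the rational completion of $N$, since $H^2(F,W)=0$ for rational $F$-modules
$W$; see \cite{Dek}.) Let $\Pi=(\#F)^{-1}\sum_{\sigma\in F}\sigma$. Put
$\hat\fn=\fn\oplus\R$, $\hat N=N\times\Z$ and $x(g,j)=(x(g),j)$.

The \emph{hull} of a bounded set $E$ is the closed symmetric convex hull of $FE$ and
of all iterated brackets of its elements. A hull with interior is the unit ball of
a model. Fix finite generating sets $\Sigma_0$ of $N$ and $\Sigma_i$ of $N\cap H_i$.
For $t\ge1$, let $T_t$ be the union of the supports of $\mu_0$ and $\check\mu_0$ and
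of the balls $\{h\in H_i:|h|_i\le\rho_i(t)\}$. Define
\begin{gather*}
b_t=\Pi\sum_{g\in T_t}\mu(g)x(g),\qquad
K^0_t=\operatorname{hull}\Big(\bigcup_{i\ge0}\rho_i(t)\Sigma_i\Big)\subset\fn,\\
K_t=\operatorname{hull}\big(K_t^0\cup\{(0,\sqrt t),\ t(b_t,1)\}\big)\subset\hat\fn,
\qquad\FF(t)=\operatorname{vol}(K_t)/t.
\end{gather*}
If $\mu$ is symmetric, then $b_t=0$, because $\Pi x(g^{-1})=-\Pi x(g)$.

\begin{theo}\label{th-class}
We have $M\asymp1/\FF$, and $V_r\asymp\FF$ for large $r$. For $t\ge1$,
\begin{equation}\label{balls}
\{g:x(g)\in K_t\}\subset B(Ct),\qquad B(t)\subset\{g:x(g)\in CK_t\}.
\end{equation}
Moreover, $\mu^{(n)}(e)\asymp M(n)$ if and only if $nb_n\in CK_n^0$ for some $C$ and
all $n$.
\end{theo}

\subsection{The maximal probability}

Let $|\cdot|_t$ be the norm with unit ball $K^0_t$. Each fixed vector has norm
$O(t^{-1/2})$. An element $h\in H_i$ is a product of $O(|h|_i)$ letters of
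$\Sigma_i^{\pm1}$ and a coset representative. By \eqref{bch1},
$|x(h)|_t\le C(|h|_i/\rho_i(t)+t^{-1/2})$ when $|h|_i\le\rho_i(t)$. Summing over
dyadic annuli gives $\sum_h\mu_i(h)\min\{1,|h|_i^2/s^2\}\le C/\Phi_i(s)$. Hence
\begin{equation}\label{moments}
\mu(G\setminus T_t)+\sum_{g\in T_t}\mu(g)|x(g)|_t^2\le\frac Ct,\qquad
|b_t-b_u|_t\le\frac C{\sqrt{ut}}\quad(1\le u\le t).
\end{equation}
The second bound follows from the first by the Cauchy--Schwarz inequality.
Comparing generators of the hulls, we obtain
\begin{equation}\label{scal}
K_{2t}\subset CK_t,\qquad K_u\subset C\sqrt{u/t}\,K_t\quad(1\le u\le t).
\end{equation}
The set $\hat N$ contains an additive lattice, and $x(\Gamma)$ is contained in one.
So both $\hat N\cap K_t$ and $\{g:x(g)\in K_t\}$ have cardinality comparable to
$t\FF(t)$.

Put $m_t=\sum_{T_t}\mu(g)x(g)$, so that $|m_t|_t\le Ct^{-1/2}$. The projected walk on
$F$ is irreducible. So $1-\sum_g\mu(g)\bar g$ is inverted on $\ker\Pi$ by a fixed
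element of $\R[F]$. We can thus solve $\chi-\sum_g\mu(g)\bar g\chi=m_t-b_t$ with
$|\chi|_t\le Ct^{-1/2}$. By \eqref{bch2}, for $g\in T_t$,
$$(-\chi)\cdot x(g)\cdot\bar g\chi=x(g)+\bar g\chi-\chi+O(t^{-1}+|x(g)|_t^2).$$
The $\mu$-weighted sum of this over $T_t$ is $b_t+O(1/t)$. Conjugate the embedding of
$\Gamma$ by $\chi$, restrict it to $T_t\times\{1\}$, and use the norm of $K_t$. Since
$(b_t,1)\in t^{-1}K_t$, the cost is at most $C/t$. Lemma \ref{lem-exit} and
Proposition \ref{pro-dir} give
\begin{equation}\label{tight}
\Pp(x(Z_j)\notin CK_t)\le Cj/t,\qquad M\gtrsim1/\FF.
\end{equation}

\begin{lem}\label{lem-fratt}
Let $R\ge1$ and $t\ge4R^4$, and let $y\in RK_t$ have time coordinate at least $t/R$.
Then $K_t\subset C(R)K'$, where $K'$ is the hull of $K_t^0\cup\{(0,\sqrt t),y\}$.
\end{lem}

\begin{proof}
Let $K^{[j]}$ be the symmetric convex hull of the brackets of length at least $j$ of
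elements of $K_t$. Write
$$y/R=\lambda t(b_t,1)+\lambda'(0,\sqrt t)+y_0+y_2,$$
with $|\lambda|,|\lambda'|\le1$, $y_0\in K^0_t$ and $y_2\in K^{[2]}$. The time
coordinate gives $\lambda\ge1/(2R^2)$. Hence $K_t\subset C(K'+K^{[2]})$. Substitute
this in a bracket of length $j$ and use $K'\subset CK_t$. We get
$K^{[j]}\subset C(K'+K^{[j+1]})$, and we conclude by nilpotency.
\end{proof}

\begin{proof}[Proof of the first inclusion in \eqref{balls}]
Let $L$ be admissible, and write $L(h)$ for $L(h,0)$. All constants below are
independent of $L$.

(1) We first follow \cite[Proposition 3.3]{CKSWZ}. Let $A_s$ be the average of $L^2$
over the ball of radius $2s$ in $H_i$. Since $L(e,1)\le C$, we have
$\sum_h\mu_i(h)L(h)^2\le C$, and so $\sum_{s\text{ dyadic}}A_s/\phi_i(s)\le C$.
Averaging $L(h)\le L(h')+L(h'h)$ over $|h'|_i\le s$ gives $L(h)^2\le CA_s$ for
$|h|_i\le s$. Hence $L(h)^2\le C(\rho/s)^2A_s$ whenever $|h|_i\le\rho$ and
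$1\le s\le\rho$. Multiplying by $s^2/\phi_i(s)$ and summing over $s$ gives
$L(h)^2\le C\Phi_i(\rho)$.

Thus $L\le C\sqrt t$ at the points $\lfloor\rho_i(t)\rfloor y$, $y\in\Sigma_i$,
$i\ge1$. By subadditivity the same holds for $i=0$ and at
$(0,\lfloor\sqrt t\rfloor)$. For large $t$, \eqref{tight} also provides $z\in\Gamma$
with $\tau(z)\asymp t$, $x(z)\in CK_t$ and $L(z)\le2\sqrt t$. By Lemma
\ref{lem-fratt}, the hull of these points and of $x(z)$ is comparable to $K_t$.
Among their $F$-images and the brackets of these, choose a basis $v_1,\dots,v_q$ of
$\hat\fn$ of maximal absolute determinant. By Cramer's rule,
$$v_l\in CK_t,\qquad K_t\subset C\sum_l[-1,1]\,v_l.$$

(2) Every element of the rational completion of a free nilpotent group has a
positive power in that group. So each rational Lie polynomial has a positive integer
multiple that is given by a group word. Now
$\bar gy=(-x(g))\cdot(gyg^{-1})\cdot x(g)$ for $y\in\hat N$,and $x(z)\in\hat N\cdot x(g)$ for some coset representative $g$. For each of the
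finitely many representatives, $x(g)$ is a rational multiple of an element of $N$.
Hence each $v_l$ is the value of one of finitely many rational Lie polynomials at
points of $\hat N$ where $L\le C\sqrt t$. A fixed multiple of $v_l$ is therefore in
$\hat N$, with $L\le C\sqrt t$. Using also the polynomial $y_1+\dots+y_q$, we find a
fixed integer $m_0\ge1$ such that, for all integers $m_l$,
$$y'=m_0\sum_lm_lv_l\in\hat N,\qquad L(y')\le C\sqrt t\,\max_l|m_l|.$$

(3) Let $y\in\hat N\cap K_t$. Apply (1) and (2) at the scale $\eps^2t$, and round $y$
to a point $y'$ of this form. By \eqref{scal}, $L(y')\le C_\eps\sqrt t$ and
$y-y'\in C\eps K_t$. For a small fixed $\eps$, \eqref{bch2} and \eqref{scal} give
$y'^{-1}y\in K_{t/2}$. So for large $t$,
$$\max_{\hat N\cap K_t}L\le C\sqrt t+\max_{\hat N\cap K_{t/2}}L.$$
For bounded $t$, the maximum is over a fixed finite set, where $L\le\|\cdot\|\le C$.
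Summing the geometric series gives $L\le C\sqrt t$ on $\hat N\cap K_t$. We pass to
$\Gamma$ by using coset representatives and \eqref{scal}.
\end{proof}

In particular, $\#B(t)\gtrsim t\FF(t)$. Given $n$, choose $m\le n$ maximizing
$a(m)\FF(m)$. If $m\ge2$ and $j=\lfloor m/2\rfloor$, then $a(j)\le Ca(2j)$, and
\eqref{nash} gives $a(m)\FF(m)\le C$. Thus $a\lesssim1/\FF$. With \eqref{tight}, we
get $M\asymp1/\FF$. So Corollary \ref{cor-main} and Theorem \ref{th-reg} apply.

For the second inclusion in \eqref{balls}, let $U=\{g:x(g)\in RK_n\}$. By
\eqref{tight} and \eqref{scal}, $\sum_{z\notin U}f_n(z)\le\eps n$ if $R$ is large. The
terms of $\sum_zf_n(g^{-1}z)f_n(z)$ with $z\notin U$ or $g^{-1}z\notin U$ then add up
to at most $2\eps nM(n)$. For small $\eps$, this is less than $\|f_n\|_2^2/2$. By
Lemma \ref{lem-cut}, $B(cn)\subset UU^{-1}$, which proves the inclusion.

\subsection{The return probability}\label{sec-return}

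Suppose that $\mu^{(n)}(e)\ge\eps M(n)$ for some large $n$. By \eqref{where} and
\eqref{balls}, $(0,n)\in C_\eps K_n$. Lemma \ref{lem-fratt} with $y=(0,n)$ gives
\begin{equation}\label{nec}
nb_n\in C'_\eps K_n^0.
\end{equation}
This proves the necessity in the last claim of Theorem \ref{th-class}.

Conversely, assume that $nb_n\in CK_n^0$ for all $n$, and put
$\bar\mu=(\mu+\check\mu)/2$. For both $\mu$ and $\bar\mu$, the set $K_t$ is comparable
to $K_t^0\times[-t,t]$. By \eqref{balls}, the two measures have comparable norms, and
$\|(y,j)\|^2\asymp\|(y,0)\|^2+|j|$. The sets $\Omega(t)=\{y:(y,0)\in B(t)\}$ have
cardinality comparable to $\FF(t)$. Also $\bar\mu\le C\mu^{(q)}$ for some $q$, since
$\check\mu_i\asymp\mu_i$ for $i\ge1$ and the support of $\mu$ generates $G$ as a
semigroup.

Fix a large $n$. Put $\lambda=1-1/n$ and
$$u(y)=\frac{\FF(n)}n\sum_{j\ge n}\lambda^j\mu^{(j)}(y^{-1}).$$
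Then $u\le C$ and $\Ee u(yX_j)\le\lambda^{-j}u(y)$ for all $j$. By Theorem
\ref{th-reg} and \eqref{where}, there are $c_0,C_1>0$ and a set $E\subset\Omega(C_1n)$
such that $\#E\gtrsim\FF(n)$, $u\ge c_0$ on $E$, and
$\Pp(X_n\in\Omega(C_1n))\ge1/2$. We show that $u(e)$ is bounded below.

(1) Let $Q$ be the symmetric chain on $\Omega=\Omega(An)$ that follows $\bar\mu$, with
jumps out of $\Omega$ suppressed. Apply Theorem \ref{th-reg} to $\bar\mu$, whose even
powers are maximal at $e$. It gives an even $m\asymp n$ with
$\bar\mu^{(m)}\gtrsim1/\FF(n)$ on $\Omega(4C_1n)$. Choose $A$ so large that the walk is
unlikely to leave $\Omega$ by time $m$. Then
$$Q^m(y,E)\ge c\qquad\text{for all }y\in\Omega(C_1n).$$

(2) For small $\delta>0$, put $w=\log(1+u/\delta)$, so that
$0\le w\le C\log(1/\delta)$. With $\Delta=w(yX_q)-w(y)$, we have
$\Ee(e^\Delta-1)\le\lambda^{-q}-1\le C/n$. Therefore
$$\Ee(e^\Delta-1-\Delta)\le C/n-\Ee\Delta.$$
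Multiply this by $\zeta(y)$, where
$\zeta=\frac2n\sum_{j<n}\mathbf 1_{\Omega(4An)}*\mu^{(j)}$, and sum over $y$. We have
$\zeta\ge1$ on $\Omega$, $\|\zeta\|_1\le C\FF(n)$ and
$\|\zeta*\mu^{(q)}-\zeta\|_1\le C\FF(n)/n$. So the right side sums to at most
$C\log(1/\delta)\FF(n)/n$. On the left side, use $\mu^{(q)}\ge c\bar\mu$, the symmetry
of $Q$, and $e^s+e^{-s}-2\ge s^2$. This gives
$$\sum_{y,y'\in\Omega}|w(y)-w(y')|^2Q(y,y')\le C\log(1/\delta)\,\FF(n)/n.$$
Replacing $Q$ by $Q^m$ multiplies the sum by at most $m$, since $1-s^m\le m(1-s)$ on
$[-1,1]$. By (1),
$$\#\{y\in\Omega(C_1n):u(y)\le\delta\}\,\log^2\frac{c_0}{2\delta}
\le C\log(1/\delta)\,\FF(n).$$
For a small fixed $\delta$, the variable $X_n$ therefore lies in this set with
probability at most $1/4$. Hence $u(e)\ge\lambda^n\,\Ee u(X_n)\ge\delta/16$.

(3) It follows that $\mu^{(k)}(e)\gtrsim1/\FF(n)$ for some $k\in[n,Cn]$. By Theorem
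\ref{th-reg}(2), there is $\eta>0$ such that $\mu^{(j)}\gtrsim1/\FF(n)$ on
$\Omega(4\eta n)$ for $k\le j\le k+\eta n$. If $C_2$ is large, every integer
$l\in[C_2n,2C_2n]$ is a sum of at most $2C_2$ such values of $j$. The
Chapman--Kolmogorov equation, with intermediate points in $\Omega(\eta n)$, gives
$\mu^{(l)}(e)\gtrsim1/\FF(l)$. This covers all large $l$, and $\mu(e)>0$ covers the
rest. Theorem \ref{th-class} is proved.\qed

\subsection{Power laws}

\begin{proof}[Proof of Theorem \ref{th-power}]
Give the elements of $F\Sigma_i$ the weight $1/\alpha_i$ for $i\ge1$, and those of
$F\Sigma_0$ the weight $1/2$. Weights add under brackets. Let $\fn_w$ be the span of
these elements and of their brackets, restricted to weight at least $w$. Choose an
$F$-invariant decomposition $\fn=\bigoplus\mathfrak m_w$ adapted to this filtration.
Then $K_t^0$ is comparable to the product of the balls of radius $t^w$ in the
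$\mathfrak m_w$.

In the BCH expansion of $x(h)$, $h\in H_i$, the terms with $l$ letters from
$\Sigma_i$ have total size $O(1+|h|_i^l)$ and lie in $\fn_{l/\alpha_i}$. A component
$x_w$ with $w\le1$ only involves $l\le\alpha_i$. As $\alpha_i$ is not an integer, this
component is $\mu$-integrable. Put
$$b=\Pi\sum_g\mu(g)\sum_{w<1}x_w(g).$$
By \eqref{moments}, $(b_{2t}-b_t)_w=O(t^{w-1})$. Summing over dyadic scales for
$w\ne1$, and using integrability for $w=1$, we get $t(b_t-b)\in CK^0_t$. So we may
replace $b_t$ by $b$ in $K_t$. Add the letters $(0,1)$ and $(b,1)$, with weights $1/2$
and $1$, and let $\hat\fn_w$ be the resulting filtration of $\hat\fn$. Then
$\FF(t)\asymp t^d$, where
\begin{equation}\label{d}
d=\int_0^\infty\dim\hat\fn_w\,dw-1.
\end{equation}
If $b=0$, Theorem \ref{th-class} gives $\mu^{(n)}(e)\asymp n^{-d}$, with the same $d$
as for $\bar\mu$. If $b\ne0$, then $|nb_n|_n\to\infty$, and \eqref{nec} gives
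$\mu^{(n)}(e)=o(n^{-d})$.

It remains to interpret the condition $b=0$. The space $\fn_1$ is spanned by
$[\fn,\fn]$ and the sets $F\Sigma_i$ with $\alpha_i<1$. So $\Pi\sum_{w<1}x_w$ is an
integrable homomorphism, with mean $b$. Conversely, every homomorphism $G\to\R$ has
the form $\beta\circ x$, with $\beta$ linear, $F$-invariant and zero on $[\fn,\fn]$. If
$\beta\ne0$ on $\Sigma_i$, the average of $|\beta\circ x|$ over the ball of radius $s$
in $H_i$ is of order $s$, so integrability forces $\alpha_i>1$. Thus an integrable
homomorphism has $\beta=0$ on $\fn_1$, and its mean is $\beta(b)$.
\end{proof}

\begin{exa}
On the discrete Heisenberg group with generators $s_1,s_2$, take $\mu=(\mu_1+\mu_2)/2$,
$H_i=\langle s_i\rangle$ and $1<\alpha_1\le\alpha_2<2$. Let $m_i$ be the mean of $\mu_i$
on $H_i\cong\Z$. Then $d=1/\alpha_1+1/\alpha_2+w$, where $w$ is the weight of the
center:
$$w=\begin{cases}
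1/\alpha_1+1/\alpha_2&\text{if }m_1=m_2=0,\\
1+1/\alpha_2&\text{if }m_1\ne0=m_2,\\
1+1/\alpha_1&\text{if }m_2\ne0.
\end{cases}$$
The return probability has order $n^{-d}$ in the first case only.
\end{exa}

\begin{thebibliography}{99}
\bibitem{BB} T. B\'enard and E. Breuillard, Local limit theorems for random walks on
nilpotent Lie groups, arXiv:2304.14551.
\bibitem{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, Disorder, entropy
and harmonic functions, \emph{Ann. Probab.} 43 (2015).
\bibitem{BG} E. Breuillard and B. Green, Approximate groups I: the torsion-free
nilpotent case, \emph{J. Inst. Math. Jussieu} 10 (2011).
\bibitem{BGT} E. Breuillard, B. Green and T. Tao, The structure of approximate groups,
\emph{Publ. Math. IH\'ES} 116 (2012).
\bibitem{CKSWZ} Z.-Q. Chen, T. Kumagai, L. Saloff-Coste, J. Wang and T. Zheng, Long range
random walks and associated geometries on groups of polynomial growth, arXiv:1807.00354.
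\bibitem{CKSWZ2} Z.-Q. Chen, T. Kumagai, L. Saloff-Coste, J. Wang and T. Zheng, Limit
theorems for some long range random walks on torsion free nilpotent groups,
arXiv:2207.11371.
\bibitem{Dek} K. Dekimpe, \emph{Almost-Bieberbach Groups: Affine and Polynomial
Structures}, Lecture Notes in Math. 1639, Springer, 1996.
\bibitem{EK} A. Erschler and A. Karlsson, Homomorphisms to $\R$ constructed from random
walks, \emph{Ann. Inst. Fourier} 60 (2010).
\bibitem{Gri} P. S. Griffin, Matrix normalized sums of independent identically
distributed random vectors, \emph{Ann. Probab.} 14 (1986).
\bibitem{GJP} P. S. Griffin, N. C. Jain and W. E. Pruitt, Approximate local limit
theorems for laws outside domains of attraction, \emph{Ann. Probab.} 12 (1984).
\bibitem{HS} W. Hebisch and L. Saloff-Coste, Gaussian estimates for Markov chains and
random walks on groups, \emph{Ann. Probab.} 21 (1993).
\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, Random walks on discrete groups:
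boundary and entropy, \emph{Ann. Probab.} 11 (1983).
\bibitem{Ngu} H. H. Nguyen, Anti-concentration of inhomogeneous random walks,
arXiv:1508.01393.
\bibitem{Pru} W. E. Pruitt, The growth of random walks and L\'evy processes,
\emph{Ann. Probab.} 9 (1981).
\bibitem{SZ1} L. Saloff-Coste and R. Zhang, Examples of stable-like random walks on
groups of polynomial growth, arXiv:2509.00970.
\bibitem{SZ2} L. Saloff-Coste and R. Zhang, Comparison of Dirichlet forms for stable-like
random walks on groups of polynomial volume growth, arXiv:2608.00811.
\bibitem{SCZ} L. Saloff-Coste and T. Zheng, Random walks on nilpotent groups driven by
measures supported on powers of generators, \emph{Groups Geom. Dyn.} 9 (2015).
\bibitem{Tao08} T. Tao, Product set estimates for non-commutative groups,
\emph{Combinatorica} 28 (2008).
\bibitem{Tao} T. Tao, Inverse theorems for sets and measures of polynomial growth,
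arXiv:1507.01276.
\bibitem{TT} R. Tessera and M. Tointon, Properness of nilprogressions and the persistence
of polynomial growth of given degree, \emph{Discrete Anal.} (2018).
\bibitem{VSC} N. Varopoulos, L. Saloff-Coste and T. Coulhon, \emph{Analysis and Geometry
on Groups}, Cambridge University Press, 1992.
\end{thebibliography}

\end{document}
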